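\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\RR}{\operatorname{R}}
\newcommand{\dd}{\operatorname{d}}
\newcommand{\EE}{\mathbb E}

\title{Randomized hardness of subgraph containment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The \emph{randomized complexity} of a graph property is the number of pairs of
vertices that a randomized algorithm has to inspect in order to decide, with
error probability at most $1/3$, whether an unknown graph has the property.

The randomized Aanderaa--Karp--Rosenberg conjecture, which is still open,
predicts that this number is $\Omega(n^2)$ for each non-trivial monotone
property of $n$-vertex graphs.

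We prove the conjecture, up to a factor $\log^2 n$, for the property
``\emph{the graph contains a copy of $H$}'', uniformly over all graphs $H$ with
at least one edge and at most $n$ vertices. The best earlier exponent for this
class, $3/2$, goes back to 1992. The bound $\Omega(n^2/\log^2n)$ also holds for
every monotone property with $n^{O(n)}$ minimal graphs, provided that each of
them has a matching of linear size.

For an arbitrary non-trivial monotone property with threshold probability $p$,
the same method gives the bound $\Omega(\min\{n^2,n/p\})$.
\end{abstract}

\maketitle

\section{Introduction}

Let $P$ be a property of graphs on an $n$-element vertex set $V$. Bob, the
hider, chooses a graph on $V$, and Alice, the seeker, wants to find out whether
it has property $P$. She names pairs of vertices one at a time, and for each
pair Bob tells her whether it is an edge.

Suppose that $P$ is non-trivial and \emph{monotone}, that is, preserved by the
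addition of edges. Rivest and Vuillemin \cite{RV} proved the conjecture of
Aanderaa and Rosenberg that a deterministic seeker then needs $\Omega(n^2)$
questions. According to the Aanderaa--Karp--Rosenberg conjecture she even needs
all $\binom n2$ of them. Kahn, Saks and Sturtevant \cite{KSS} confirmed this
when $n$ is a prime power. Csern\'ak and Soukup \cite{CS} showed that the
conjecture fails on infinite vertex sets, although for several natural
properties, such as containing a given star, the seeker still has to ask many
pairs; see also \cite{EKK}.

If the seeker may toss coins, then even the analogue of the Rivest--Vuillemin
theorem is open. The \emph{randomized Aanderaa--Karp--Rosenberg conjecture},
attributed to Karp and Yao (see \cite{SaWi,SuWa}), says that $\Omega(n^2)$
questions are still necessary. Yao \cite{Ya} obtained the first superlinear
bound. It was raised to $\Omega(n^{5/4})$ by King \cite{Ki}, to
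$\Omega(n^{4/3})$ by Hajnal \cite{Ha}, and, for algorithms that never err, to
$\Omega(n^{4/3}\log^{1/3}n)$ by Chakrabarti and Khot \cite{CK}. Bounds depending
on the threshold probability were given in \cite{FKW} and \cite{OSSS}. Very
recently Sun and Wang \cite{SuWa} reached $\Omega(n^{3/2})$.

Every monotone property is a disjunction of properties of the form
\begin{itemize}
\item[$(S_H)$] ``\emph{the graph contains a copy of $H$}''.
\end{itemize}
For a fixed $H$ and large $n$ the conjecture is easy for $S_H$. The difficulty
lies in graphs $H$ that grow with $n$, for instance spanning ones. In 1992
Gr\"oger \cite{Gr} proved that for every $H$ an algorithm that never errs needs
$\Omega(n^{3/2})$ questions. To our knowledge no larger exponent has been
obtained for this class; see \cite{KP} and \cite{SuWa}.

In this paper we show that the right exponent is $2$.

In section \ref{sc:contain} we prove that for every graph $H$ with at least one
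edge and at most $n$ vertices, a randomized seeker needs
\[
\Omega\bigl(n^2/\log^2n\bigr)
\]
questions to decide $S_H$, even if she may err with probability $1/3$. The
implied constant is absolute (see Theorem \ref{tm:main}). The main step applies
to every monotone property whose minimal graphs are not too numerous and have
no small vertex cover (see Theorem \ref{tm:few}). If $H$ has an independent set
of linear size, we obtain $\Omega(n^2)$ with no logarithmic loss (see Theorem
\ref{tm:alpha}). Kulkarni and Podder \cite{KP} left open the randomized bound
$\Omega(\alpha(H)n)$, where $\alpha(H)$ is the independence number; Theorem
\ref{tm:main} gives it up to the factor $\log^2n$.

Like most earlier proofs, ours ends by placing a set of edges that guarantees
$P$ disjointly from a set of non-edges that excludes $P$. For arbitrary sets of
this kind, such a placement may be impossible once both have about $n^{3/2}$
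elements. We therefore choose the set of non-edges inside a sparse random
graph. There it has to be unusually small, because Alice must be able to find a
third of it, and she cannot find edges of a random graph much faster than by
guessing.

We do not settle the conjecture for arbitrary monotone properties. In section
\ref{sc:general} we show what the same idea gives for them: the threshold bound
of Friedgut, Kahn and Wigderson \cite{FKW} extends, in the worst case, to
algorithms that may err, and its logarithmic term can be removed (see Theorem
\ref{tm:threshold}).

\section{Basic notions and notation}

We identify a graph on $V$ with its edge set, a subset of $[V]^2$. Since we will
often fix the status of some pairs in advance, we work, as in \cite{CS}, with a
set $E^*$ of allowed pairs. All sets are finite.

\begin{definition}
A \emph{property} is a family $P$ of subsets of $E^*$. It is \emph{monotone} if
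it is closed under taking supersets. A monotone property is \emph{non-trivial}
if $\emptyset\notin P$ and $E^*\in P$. A \emph{graph property on $V$} is a
property with $E^*=[V]^2$ which is invariant under the permutations of $V$.
\end{definition}

\begin{definition}
A \emph{decision tree of length $q$} is a deterministic rule by which Alice asks
at most $q$ distinct elements of $E^*$, each depending on the earlier answers,
and then announces a verdict. A \emph{strategy of length $q$} is a probability
distribution on such trees. Bob chooses the hidden set $E\subset E^*$
independently of the tree.

A strategy is \emph{correct} for $P$ if, for every $E\subset E^*$, its verdict
on whether $E\in P$ is right with probability at least $2/3$. The
\emph{randomized complexity} $\RR(P)$ is the least length of a correct strategy.
\end{definition}

An algorithm that never errs and asks at most $q$ questions in expectation on
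every input can be stopped after $\lfloor 3q\rfloor$ questions. So our lower
bounds apply to such algorithms as well, up to a factor $3$.

If we declare some pairs to be edges and some others to be non-edges, we obtain
a property of the subsets of the remaining pairs, called a \emph{restriction} of
$P$. Its complexity is at most $\RR(P)$. The \emph{dual} of $P$ is
$P^*=\{Z\subset E^*:E^*\setminus Z\notin P\}$. Reversing all answers and the
verdict shows that $\RR(P^*)=\RR(P)$.

\begin{definition}
Let $P$ be a non-trivial monotone property. A \emph{witness} of $P$ is an
inclusion-minimal member of $P$. A \emph{blocker} of $P$ is a set $Z\subset E^*$
which meets every witness, that is, a member of $P^*$.
\end{definition}

Thus the minimal blockers of $P$ are the witnesses of $P^*$. Witnesses of graph
properties are counted as labelled graphs.

The following observation is standard; see \cite{Ni}.

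\begin{lemma}\label{lm:sens}
Let Alice follow a correct strategy for a non-trivial monotone property $P$.
If Bob hides a witness $W$, then each element of $W$ is asked with probability
at least $1/3$. If he hides $E^*\setminus Z$ for a minimal blocker $Z$, then the
same holds for each element of $Z$. In particular, $|W|\le 3\RR(P)$ and
$|Z|\le3\RR(P)$.
\end{lemma}

\begin{proof}
Let $e\in W$. The probabilities of a positive verdict on $W$ and on
$W\setminus\{e\}$ differ by at least $1/3$. A tree which does not ask $e$ on $W$
gives the same verdict on both sets. This proves the first statement, and
summing over $e$ gives $|W|/3\le\RR(P)$. For blockers, pass to the dual.
\end{proof}

For a graph $G$, let $e(G)$ be the number of edges, $\dd_G(v)$ the degree of
$v$, $N_G(v)$ its neighbourhood, and $\Delta(G)$ the maximum degree. We write
$\alpha(G)$ for the independence number and $\tau(G)$ for the least size of a
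vertex cover. The \emph{degeneracy} of $G$ is the largest minimum degree of a
subgraph. If it is at most $k$, then the vertices of any subgraph can be ordered
so that each has at most $k$ earlier neighbours. Let
$[X,Y]=\{\{x,y\}:x\in X,\ y\in Y,\ x\ne y\}$. A \emph{$p$-random subset}
contains each element independently with probability $p$. Logarithms are
natural.

\section{Properties which are hard for a randomized seeker}\label{sc:contain}

Our main result is the following.

\begin{theorem}\label{tm:main}
There is an absolute constant $c>0$ such that if $H$ is a graph with at least
one edge and at most $n$ vertices, then the property $S_H$ of $n$-vertex graphs,
\[
\text{``the graph contains a copy of $H$''},
\]
satisfies $\RR(S_H)\ge c\,n^2/\log^2n$.
\end{theorem}

Adding isolated vertices to $H$ does not change $S_H$, so from now on $H$ has
exactly $n$ vertices. Then $\alpha(H)+\tau(H)=n$, and we prove one bound for
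each of the two summands.

\begin{theorem}\label{tm:alpha}
If $H$ has $n$ vertices and at least one edge, then
$\RR(S_H)\ge\alpha(H)^2/180$.
\end{theorem}

The second bound holds for a much wider class of properties.

\begin{theorem}\label{tm:few}
Let $P$ be a non-trivial monotone graph property on $n$ vertices, let $\tau$ be
a positive integer, and let $\lambda\ge\log n$. If
\begin{enumerate}[(i)]
\item $P$ has at most $e^{\lambda n}$ witnesses, and
\item $\tau(W)\ge\tau$ for every witness $W$,
\end{enumerate}
then $\RR(P)\ge10^{-9}\,\tau^2/\lambda^2$.
\end{theorem}

For example, let $\mathcal H$ be a non-empty family of at most $n^{Cn}$ graphs
on $n$ vertices, each with a matching of size $\varepsilon n$. Then containing
some member of $\mathcal H$ has complexity
$\Omega_{C,\varepsilon}(n^2/\log^2n)$. By duality, Theorem \ref{tm:few} remains
true with minimal blockers in place of witnesses.

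\begin{proof}[Proof of Theorem \ref{tm:main} from Theorems \ref{tm:alpha} and
\ref{tm:few}]
If $\alpha(H)\ge n/2$, then $\RR(S_H)\ge n^2/720$. Otherwise $\tau(H)>n/2$. The
witnesses of $S_H$ are the copies of $H$, and there are at most
$n!\le e^{n\log n}$ of them. So Theorem \ref{tm:few} applies with
$\lambda=\log n$ and $\tau=\tau(H)$.
\end{proof}

We start with Theorem \ref{tm:alpha}, for which we recall a well-known example.

\begin{lemma}\label{lm:orand}
Let $U$ and $Y$ be disjoint non-empty sets and $E^*=[U,Y]$. The property ``some
vertex of $U$ is joined to all vertices of $Y$'' has complexity at least
$|U||Y|/36$.
\end{lemma}

\begin{proof}
For each $u\in U$, Bob deletes from $E^*$ one pair $e_u$ at $u$, chosen
uniformly and independently. The deleted pairs form a minimal blocker, so each
$e_u$ is asked with probability at least $1/3$.

Fix $u$, the decision tree, and the other deleted pairs. Until $e_u$ is asked,
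the play agrees with the one in which all pairs at $u$ are edges. Hence $e_u$ is
among the first $\lfloor|Y|/6\rfloor$ pairs asked at $u$ with probability at
most $1/6$. Thus, with probability at least $1/6$, Alice asks at least $|Y|/6$
pairs at $u$. Summing over $u$, the expected number of questions is at least
$|U||Y|/36$.
\end{proof}

The next proof joins $\tau(H)-1$ vertices to everything. This device is familiar
from the work of K\'aszonyi and Tuza \cite{KT} on saturated graphs; compare also
the quantum lower bound in terms of $\alpha(H)$ in \cite{KP}.

\begin{proof}[Proof of Theorem \ref{tm:alpha}]
Write $\alpha=\alpha(H)$ and $\tau=\tau(H)\ge1$. Let $C$ be a vertex cover of
$H$ of size $\tau$, and let $I$ be the independent set formed by the other
$\alpha$ vertices. Put
\[
r=\max_{v\in C}|I\setminus N_H(v)|,
\]
and let $v_0\in C$ attain this maximum.

Split $V$ into a set $F$ of size $\tau-1$ and a set $X$ of size $\alpha+1$, and
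declare all pairs of $[F,V]$ to be edges. Then
\begin{equation}\label{eq:star}
\text{if some $u\in X$ has at most $r$ non-neighbours, the graph contains $H$.}
\end{equation}
Indeed, map $C\setminus\{v_0\}$ onto $F$, map $v_0$ to $u$, and map $I$ onto
$X\setminus\{u\}$ so that each non-neighbour of $u$ is the image of a vertex of
$I\setminus N_H(v_0)$.

We distinguish three cases.

\smallskip\noindent{\bf Case 1.} $r\ge\alpha/10$.

If $X$ spans no edge, then $F$ is a vertex cover, so the graph does not contain
$H$. Hence the restriction of $S_H$ to $[X]^2$ is non-trivial. By
\eqref{eq:star}, a minimal blocker of this restriction has degree at least $r+1$
at each vertex of $X$. Lemma \ref{lm:sens} gives
$\RR(S_H)\ge(\alpha+1)(r+1)/6\ge\alpha^2/60$.

\smallskip\noindent{\bf Case 2.} $r<\alpha/10$ and $\tau\ge\alpha/10$.

Now $e(H)\ge\tau(\alpha-r)\ge9\alpha^2/100$. A copy of $H$ is a witness, so
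$\RR(S_H)\ge3\alpha^2/100$ by Lemma \ref{lm:sens}.

\smallskip\noindent{\bf Case 3.} $r<\alpha/10$ and $\tau<\alpha/10$.

In particular $\alpha>10$. Split $X$ into sets $U$ and $Y$ with
$|U|=\lceil\alpha/2\rceil$ and $|Y|=\lfloor\alpha/2\rfloor+1$, and pick
$Y_0\subset Y$ of size $r$. Declare that $U$ is complete, $Y$ is independent,
and there is no edge between $U$ and $Y_0$. The remaining pairs are those of
$[U,Y\setminus Y_0]$.

We claim that the graph contains $H$ iff some $u\in U$ is joined to all of
$Y\setminus Y_0$. One direction follows from \eqref{eq:star}. For the other,
consider an embedding of $H$; it is a bijection onto $V$. A vertex of $C$ has at
most $r+\tau-1<\alpha/5$ non-neighbours in $H$, whereas a vertex of $Y$ has at
least $\lfloor\alpha/2\rfloor>\alpha/5$ non-neighbours. So $Y$ lies in the image
of $I$. Since $|F|<|C|$, some $v\in C$ is mapped to a vertex $u\in U$. The
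non-neighbours of $u$ are in $Y$, so they are images of vertices of
$I\setminus N_H(v)$, and there are at most $r$ of them. They include $Y_0$.
Thus $u$ is joined to all of $Y\setminus Y_0$.

By Lemma \ref{lm:orand},
$\RR(S_H)\ge\frac1{36}\cdot\frac\alpha2\cdot\frac{2\alpha}5=\alpha^2/180$.
\end{proof}

The proof of Theorem \ref{tm:few} rests on three lemmas.

The first one is the key. Friedgut, Kahn and Wigderson \cite{FKW} used the fact
that an algorithm which never errs, when run on a sparse random graph, produces
a certificate with few edges. We show that \emph{every} minimal certificate
inside a sparse random set is small, even if the algorithm may err and so
produces no certificate at all.

\begin{lemma}\label{lm:host}
Let $P$ be a non-trivial monotone property and let $\Gamma$ be a $p$-random
subset of $E^*$. Let $b(\Gamma)$ be the largest size of a minimal blocker
contained in $\Gamma$, or $0$ if there is none. Then
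\[
\EE\, b(\Gamma)\le9p\RR(P).
\]
The same holds with witnesses in place of minimal blockers.
\end{lemma}

\begin{proof}
Fix a correct strategy of length $q=\RR(P)$. For a leaf $\ell$ of a decision
tree $T$, let $Z_\ell$ be the set of pairs answered ``no'' on the way to $\ell$.
Put
\[
y(T,\Gamma)=\max\{|Z_\ell|:\text{$\ell$ is a leaf of $T$ and }Z_\ell\subset\Gamma\}.
\]
The leaf reached by always answering ``yes'' qualifies, so this is well defined.

A leaf is determined by the set of moves in which the answer was ``no''. Hence
at most $\binom qj$ leaves have $|Z_\ell|=j$, and for each fixed $T$
\[
\EE_\Gamma\, e^{y(T,\Gamma)}\le\sum_\ell e^{|Z_\ell|}p^{|Z_\ell|}
\le\sum_{j=0}^q\binom qj(ep)^j\le e^{epq}.
\]
By Jensen's inequality, $\EE_\Gamma\,y(T,\Gamma)\le epq$.

Now fix $\Gamma$ and a minimal blocker $Z\subset\Gamma$, and let Bob hide
$E^*\setminus Z$. By Lemma \ref{lm:sens} the expected number of negative answers
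is at least $|Z|/3$. All of them concern pairs of $\Gamma$, so their number is at
most $y(T,\Gamma)$. Thus $b(\Gamma)\le3\,\EE_T\,y(T,\Gamma)$. Averaging over
$\Gamma$ gives $\EE\,b(\Gamma)\le3epq\le9pq$.
\end{proof}

The second lemma will take care of very sparse witnesses. It is a case of the
``swap bound'' of Sun and Wang \cite[Lemma 6]{SuWa}. We include their argument
for completeness.

\begin{lemma}\label{lm:swap}
Let $P$ be a non-trivial monotone graph property on $N$ vertices. If a witness
of $P$ has $k$ non-isolated vertices and maximum degree $\Delta$, then
\[
k(N-\Delta-1)\le24\Delta\RR(P).
\]
\end{lemma}

\begin{proof}
Let $Q$ be a uniformly random copy of the witness. Independently choose a
uniformly random ordered pair $(u,v)$ of distinct vertices, and obtain $Q'$ from
$Q$ by exchanging $u$ and $v$. Draw a tree from a correct strategy of length
$q=\RR(P)$, and run it on both graphs.

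Suppose that $u$ is not isolated in $Q$, and let $x$ be its first neighbour in a
fixed order of the vertices. Given $Q$ and $u$, the pair $\{u,x\}$ is asked on
$Q$ with probability at least $1/3$, independently of $v$. This pair is not in
$Q'$ if $v\notin\{x\}\cup N_Q(x)$, which holds for at least $N-\Delta-1$ choices
of $v$. So the two plays differ with probability at least
\[
\rho=\frac{k(N-\Delta-1)}{3N(N-1)}.
\]
The pairs $(Q,Q')$ and $(Q',Q)$ have the same distribution. Hence, with
probability at least $\rho/2$, the first difference occurs at a pair of
$Q'\setminus Q$.

On the other hand, fix $Q$ and the tree. A non-edge $\{y,z\}$ of $Q$ belongs to
$Q'$ only if $\{u,v\}$ consists of one of $y,z$ and a $Q$-neighbour of the other.
This has probability at most $2\Delta/\binom N2$. At most $q$ pairs are asked on
$Q$, so $\rho/2\le2q\Delta/\binom N2$, as required.
\end{proof}

The third lemma is a packing result. Its proof combines a random partial
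placement, in the spirit of Hajnal \cite{Ha} and of Bollob\'as, Kostochka and
Nakprasit \cite{BKN}, with the switching argument of Sauer and Spencer
\cite{SS}.

\begin{lemma}\label{lm:pack}
Let $G$ and $L$ be graphs on the same set $V$ of $N\ge2$ vertices, and let $k$
be the degeneracy of $L$. Assume that
\begin{enumerate}[(a)]
\item $\Delta(G)\,e(L)\le N^2/100$,
\item $k\,e(G)\le N^2/100$,
\item $\Delta(L)\log N\le N/100$.
\end{enumerate}
Then some permutation $\pi$ of $V$ maps no edge of $L$ to an edge of $G$.
\end{lemma}

\begin{proof}
We may assume that $\Delta=\Delta(G)\ge1$. An edge of $L$ which is mapped to an
edge of $G$ will be called a \emph{conflict}. Let
\[
B=\{v:\dd_L(v)>N/(10\Delta)\}\quad\text{and}\quad
A=\{x:\dd_G(x)\le4e(G)/N\}.
\]
Then $|A|\ge N/2$, and $|B|\le20\Delta e(L)/N\le N/5$ by (a).

First we define $\pi$ on $B$. Order $B$ so that each vertex has at most $k$
earlier $L$-neighbours in $B$. In this order, choose $\pi(v)$ uniformly among
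those unused vertices of $A$ which are not $G$-adjacent to the image of an
earlier $L$-neighbour of $v$. By (b), the number of choices is at least
\[
\frac N2-\frac N5-\frac{4k\,e(G)}N\ge\frac N4.
\]
No conflict arises inside $B$.

For $x\in V$ let
\[
\sigma(x)=\sum_{v\in B,\ \pi(v)\in N_G(x)}\dd_L(v).
\]
By (c), the contribution of each $v\in B$ to this sum is at most
$M=N/(100\log N)$. Given the earlier choices, its expectation is at most
$4\Delta\dd_L(v)/N$. By (a), these bounds add up to at most $0.08N$. Using
$e^t\le1+2t$ for $0\le t\le1$, we obtain
\[
\EE\,e^{\sigma(x)/M}\le e^{0.16N/M}=N^{16}.
\]
So $\sigma(x)>0.18N$ has probability at most $N^{16}/N^{18}=N^{-2}$. Thus we can
fix $\pi$ on $B$ so that $\sigma(x)\le0.18N$ for all $x\in V$.

Extend this map to a permutation $\pi$ of $V$ with as few conflicts as possible.
Assume that there is a conflict. It has an endpoint $v\notin B$. Consider the
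sets
\begin{align*}
X_1&=\{w:\text{$w\in N_L(y)$ for some $y$ with }\pi(y)\in N_G(\pi(v))\},\\
X_2&=\{w:\text{$\pi(w)\in N_G(\pi(y))$ for some }y\in N_L(v)\}.
\end{align*}
Note that $v\in X_1$. Treating the cases $y\in B$ and $y\notin B$ separately, we
get
\[
|X_1|\le\sigma(\pi(v))+\Delta\cdot\frac N{10\Delta}\le0.28N.
\]
Moreover, $|X_2|\le\Delta\dd_L(v)\le N/10$, $|N_L(v)|\le N/10$ and $|B|\le N/5$.
So there is a vertex
\[
w\notin X_1\cup X_2\cup N_L(v)\cup B.
\]
Exchange the values $\pi(v)$ and $\pi(w)$. The pair $\{v,w\}$ is not in $L$.
There is now no conflict at $w$ because $w\notin X_1$, and none at $v$ because
$w\notin X_2$. The other pairs, and the values on $B$, are unaffected. So the
number of conflicts has decreased, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tm:few}]
Write $q=\RR(P)$ and $c=10^{-9}$, and assume for a contradiction that
\begin{equation}\label{eq:assume}
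q<c\,\tau^2/\lambda^2.
\end{equation}
Since $q\ge1$, we have $n\ge\tau>30000\lambda$. In particular $n>20000$ and
$\lambda>1$.

For $S\subset V$ with $|S|<\tau$, let $P_S$ be the restriction of $P$ obtained
by declaring all pairs of $[S,V]$ to be edges. It is a monotone graph property
on $V\setminus S$ with $\RR(P_S)\le q$. Up to isomorphism it depends only on
$|S|$. We will use the following facts.
\begin{enumerate}[(P1)]
\item Every $G\in P_S$ has $\tau(G)\ge\tau-|S|$, because a cover of $G$ together
with $S$ covers $G\cup[S,V]$. In particular $P_S$ is non-trivial.
\item $P_S$ has at most $e^{\lambda n}$ witnesses. Indeed, if $W$ is one of them,
then $W\cup[S,V]$ contains a witness $W'$ of $P$, and
$W=W'\cap[V\setminus S]^2$ by the minimality of $W$.
\item If $G\in P_S$, $v\in V\setminus S$ and $|S|+1<\tau$, then
$G-v\in P_{S\cup\{v\}}$, by monotonicity.
\end{enumerate}

We divide the argument into four stages.

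\medskip\noindent{\bf Stage 1.} \emph{A smallest witness without large degrees.}

Let $s_0=\lfloor\tau/2\rfloor$. For $s\le s_0$, let $m_s\ge1$ be the least number
of edges of a member of $P_S$, where $|S|=s$, and let $G_s$ attain this minimum.
By (P3), $m_{s+1}\le m_s-\Delta(G_s)$ for $s<s_0$. If we had
$\Delta(G_s)>2\lambda m_s/s_0$ for every $s<s_0$, then
\[
m_{s_0}\le e^{-2\lambda}m_0<e^{-2\lambda}n^2\le1,
\]
which is impossible. So we can fix $s<s_0$ and $S$ with $|S|=s$ such that
$G=G_s$ and $m=m_s$ satisfy
\begin{equation}\label{eq:deg}
\Delta(G)\le2\lambda m/s_0\le6\lambda m/\tau.
\end{equation}
Put $N=n-s\ge n/2$. Every witness of $P_S$ has at least $m$ edges. The graph $G$
is itself a witness, so by Lemma \ref{lm:sens}
\begin{equation}\label{eq:mup}
m\le3q.
\end{equation}

\medskip\noindent{\bf Stage 2.} \emph{The witness $G$ is not too sparse.}

Delete from $G$ the $t=\lfloor\tau/4\rfloor$ vertices of largest degree, and add
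them to $S$ to form $S'$. Then $|S'|\le3\tau/4$. By (P3) the remaining graph
contains a witness $W$ of $P_{S'}$. By \eqref{eq:mup} and \eqref{eq:assume},
\[
\Delta(W)\le\frac{2m}{t+1}\le\frac{8m}\tau\le\frac{24q}\tau\le\frac n{16}.
\]
By (P1), $W$ has at least $\tau/4$ non-isolated vertices. The property $P_{S'}$
has at least $n/4$ vertices, so Lemma \ref{lm:swap} gives
\[
\frac\tau4\cdot\frac n8\le24\cdot\frac{8m}\tau\cdot q.
\]
Together with \eqref{eq:assume}, this yields
\begin{equation}\label{eq:mlow}
m\ge\frac{\tau^2n}{6144\,q}\ge10^5\lambda^2n.
\end{equation}

\medskip\noindent{\bf Stage 3.} \emph{A small blocker inside a random graph.}

Let
\[
p=2\lambda n/m.
\]
By \eqref{eq:mlow}, we have $p\le2\cdot10^{-5}/\lambda<1$. By \eqref{eq:mup} and
\eqref{eq:assume}, we have $pn\ge2\lambda n^2/(3q)\ge6\log n$.

Let $\Gamma$ be a $p$-random subset of $[V\setminus S]^2$, and consider the
following four events.
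\begin{enumerate}[(1)]
\item $\Gamma$ is a blocker of $P_S$.
\item Every minimal blocker of $P_S$ contained in $\Gamma$ has at most $18pq$
edges.
\item $\Delta(\Gamma)\le2pn$.
\item For each $j\ge1$, every set of $j$ vertices spans at most
$pj^2+3\lambda j$ edges of $\Gamma$.
\end{enumerate}
By (P2), event (1) fails with probability at most
$e^{\lambda n}(1-p)^m\le e^{-\lambda n}$. By Lemma \ref{lm:host} and Markov's
inequality, (2) fails with probability at most $1/2$. By the Chernoff bound, (3)
fails with probability at most $ne^{-pn/3}\le1/n$. Finally, the number $\xi$ of
edges spanned by a given $j$-set satisfies
\[
\EE\,e^\xi=\bigl(1+(e-1)p\bigr)^{\binom j2}\le e^{pj^2},
\]
so (4) fails with probability at most
$\sum_{j\ge1}n^je^{-3\lambda j}\le1/n$.

Thus we can fix $\Gamma$ satisfying (1)--(4), and a minimal blocker
$L\subset\Gamma$ of $P_S$. Then
\begin{equation}\label{eq:L}
e(L)\le18pq\quad\text{and}\quad\Delta(L)\le2pn.
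\end{equation}

Let $k$ be the degeneracy of $L$, and take a subgraph of $L$ with minimum degree
$k$, on $j$ vertices say. It has at least $jk/2$ edges. So $jk\le36pq$ by
\eqref{eq:L}, and $k\le2pj+6\lambda$ by (4). Multiplying the latter inequality
by $k$ gives $k^2\le72p^2q+6\lambda k$, and therefore
\begin{equation}\label{eq:k}
k\le9p\sqrt q+6\lambda.
\end{equation}

\medskip\noindent{\bf Stage 4.} \emph{Packing $G$ and $L$.}

We check the assumptions of Lemma \ref{lm:pack} on the vertex set $V\setminus S$.
Recall that $pm=2\lambda n$ and $\tau\le n\le2N$.

By \eqref{eq:deg}, \eqref{eq:L} and \eqref{eq:assume},
\[
\Delta(G)\,e(L)\le\frac{6\lambda m}\tau\cdot18pq=\frac{216\lambda^2nq}\tau
\le216c\,n^2\le\frac{N^2}{100}.
\]
By \eqref{eq:k}, \eqref{eq:mup} and \eqref{eq:assume},
\[
k\,e(G)\le18\lambda n\sqrt q+18\lambda q\le(18\sqrt c+18c)\,n^2\le\frac{N^2}{100}.
\]
By \eqref{eq:L} and the upper bound on $p$,
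\[
\Delta(L)\log N\le2pn\lambda\le4\cdot10^{-5}n\le\frac N{100}.
\]

So there is a permutation $\pi$ of $V\setminus S$ such that $\pi^{-1}(G)$ is
disjoint from $L$. But $\pi^{-1}(G)$ is a witness of $P_S$, and $L$ is a blocker
of $P_S$. This contradiction proves Theorem \ref{tm:few}.
\end{proof}

\noindent{\bf Problems:}
(1) Can the factor $\log^2n$ be removed from Theorem \ref{tm:main}? By Theorem
\ref{tm:alpha} and Lemma \ref{lm:sens}, only graphs with $\alpha(H)=o(n)$ and
$e(H)=o(n^2)$ need to be considered.

\noindent(2) Is $\RR(P)\ge n^{2-o(1)}$ for every non-trivial monotone graph
property with $n^{O(n)}$ witnesses, with no assumption on their vertex covers?

\section{On the randomized conjecture for arbitrary monotone properties}
\label{sc:general}

Let $G(n,p)$ denote a $p$-random subset of $[V]^2$, where $|V|=n$. Suppose that
$G(n,p)$ has the non-trivial monotone property $P$ with probability $1/2$.
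Friedgut, Kahn and Wigderson \cite{FKW} proved that an algorithm for $P$ which
never errs needs $\Omega(\min\{n/p,\ n^2/\log n\})$ questions in expectation.

Their argument packs a certificate found in the random graph with a certificate
of the opposite kind. Lemma \ref{lm:host} lets us do this for algorithms that may
err. In particular, the conjectured quadratic bound holds whenever $p=O(1/n)$ or
$1-p=O(1/n)$.

\begin{theorem}\label{tm:threshold}
Let $P$ be a non-trivial monotone graph property on $n$ vertices, and let
$1/n\le p\le1$. If $G(n,p)$ has property $P$ with probability at least $1/2$, or
$G(n,1-p)$ fails to have property $P$ with probability at least $1/2$, then
\[
\RR(P)\ge\frac n{500p}.
\]
\end{theorem}

\begin{proof}
The second assumption is the first one for $P^*$, so it is enough to treat the
first. Write $q=\RR(P)$ and assume that $pq<n/500$.

Let $K=\lceil5np\rceil$, so $5\le K\le6np$. The probability that for some
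$j\ge1$ a set of $j$ vertices spans at least $Kj$ edges of $G(n,p)$ is at most
\[
\sum_{j=1}^n\left[\frac{en}j\Bigl(\frac{ejp}{2K}\Bigr)^K\right]^j
\le\sum_{j=1}^n\left[\frac{en}j\Bigl(\frac{0.28\,j}n\Bigr)^5\right]^j
\le\sum_{j\ge1}0.005^j<0.01.
\]
Outside this event the degeneracy of $G(n,p)$ is at most $2K$. By Lemma
\ref{lm:host} and Markov's inequality, $G(n,p)$ contains a witness with more
than $36pq$ edges with probability at most $1/4$. Since it contains some witness
with probability at least $1/2$, there is a witness $W$ of degeneracy at most
$2K$ with at most $72pq$ non-isolated vertices.

Let $Z$ be any minimal blocker. Then $e(Z)\le3q$ by Lemma \ref{lm:sens}, so the
set
\[
A=\{v\in V:\dd_Z(v)\le12q/n\}
\]
has at least $n/2$ elements.

Order the non-isolated vertices of $W$ so that each has at most $2K$ earlier
neighbours. Map them into $A$ one by one, avoiding the vertices already used and
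the $Z$-neighbours of the images of earlier neighbours. At each step the number
of vertices to avoid is at most
\[
72pq+2K\cdot\frac{12q}n\le216pq<\frac n2,
\]
so the process never gets stuck. We obtain a copy of the witness $W$ which is
disjoint from the blocker $Z$, a contradiction.
\end{proof}

\end{document}
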